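\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hm}{\mathcal{H}}
\newcommand{\leb}{\mathcal{L}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\on}{\mathbin{\llcorner}}
\newcommand{\wlim}{\lim\nolimits_\omega}

\begin{document}

\title{Regularity of area minimizing currents in Hadamard spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior regularity for solutions of Plateau's problem of any dimension in any Hadamard space, locally compact or not. The support of an area minimizing integral $n$-current is a topological $n$-manifold, with bi-H\"older charts, on an open dense set. Where the density is less than $2$, the singular set has Hausdorff dimension at most $n-2$. In contrast to Almgren's theorem, the full singular set can have positive $n$-dimensional measure. We also obtain an analog of Allard's theorem for stationary varifolds in Hadamard spaces. The proofs rest on a rigidity theorem for ultra-limits of such varifolds.
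\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Plateau's problem has two parts. One has to find an object of least area with a given boundary, and one has to show that this object is a surface. In Hadamard spaces, that is, complete ${\rm CAT}(0)$ spaces, the first part is well understood. Least area discs were constructed by Nikolaev \cite{Nik79} and, in all proper metric spaces, by Lytchak and Wenger \cite{LW17}. Guo and Wenger \cite{GW} used ultra-completions to dispense with local compactness; see \cite{IW26}, \cite{LSt26} for recent developments. In higher dimensions, Wenger \cite{Wen05} solved the problem in every Hadamard space within the class of integral currents of Ambrosio and Kirchheim \cite{AK00}. The mass of these solutions is now controlled by sharp inequalities \cite{OAI26}, \cite{Lyt26}.

Much less is known about the second part. The local structure of minimal discs in Hadamard spaces was described by Stadler \cite{Sta21}. For currents and varifolds in Euclidean space there are the theorems of De Giorgi \cite{DG61}, Reifenberg \cite{Rei60}, Allard \cite{All72} and Almgren \cite{Alm00}. Regularity on a dense open set was extended to Hilbert spaces by Ambrosio, De Lellis and Schmidt \cite{ADS18} and by De Pauw and Z\"ust \cite{DZ19}. All these proofs compare the surface with graphs over planes. A general Hadamard space offers neither planes nor graphs. Minimizing currents still satisfy a monotonicity formula \cite{Wen06}, but to our knowledge it was not known whether their support must have even one manifold point. The aim of this paper is to prove partial regularity in this generality.

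Throughout, $n\geq 2$ and $b_n$ is the volume of the unit ball in $\R^n$. An integral current $T\in\bI_n(X)$ is \emph{area minimizing} if its mass $\mass(T)$ is least among all integral currents with boundary $\partial T$. For a measure $\mu$ on $X$ put
$$\Theta(x,r):=\frac{\mu(B(x,r))}{b_nr^n},\qquad \Theta(x):=\lim_{r\to0}\Theta(x,r).$$
Given $\alpha\in(0,1)$, we call $x\in\spt\mu$ an \emph{$\alpha$-regular point} if some open neighborhood of $x$ in $\spt\mu$ admits a homeomorphism onto an open subset of $\R^n$ which is $\alpha$-H\"older and has an $\alpha$-H\"older inverse. For a current $T$ these notions refer to its mass measure $\mu=\|T\|$.

\begin{thm}\label{thm:main}
Let $X$ be a Hadamard space, let $T\in\bI_n(X)$ be area minimizing, and let $\alpha\in(0,1)$. Set $M:=\spt T\setminus\spt\partial T$.
\begin{enumerate}
\item[(i)] The $\alpha$-regular points form an open dense subset of $M$, which contains every point with $\Theta=1$.
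\item[(ii)] The set of points of $M$ at which $\Theta$ is not an integer has Hausdorff dimension at most $n-2$.
\end{enumerate}
In particular, the relatively open set $\{\Theta<2\}\subset M$ is a topological $n$-manifold outside a relatively closed set of Hausdorff dimension at most $n-2$.
\end{thm}

We do not assume that $X$ is locally compact or finite dimensional, or that its geodesics can be extended. The bound in (ii) is attained. Indeed, let $X$ be the product of $\R^{n-2}$ with a flat cone of total angle $\beta\in(2\pi,4\pi)$. Every ball in $X$ is area minimizing, and the density along the axis is $\beta/2\pi$.

In Euclidean space the entire singular set has dimension at most $n-2$ by \cite{Alm00}. This fails badly in our setting, and ``dense'' in (i) cannot be replaced by ``of full measure''.

\begin{thm}\label{thm:example}
For every $n\geq2$ there exist a compact Hadamard space $X$ and an area minimizing current $T\in\bI_n(X)$ such that the set of points of $\spt T\setminus\spt\partial T$ near which $\spt T$ is not a topological $n$-manifold has positive $\hm^n$-measure.
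\end{thm}

The proof of Theorem~\ref{thm:main}(i) uses minimality only through its first variation. In the following definition $\varrho_p:=d(p,\cdot)$, and $\nabla$ is the tangential gradient along the measure; see Section~\ref{sec:prelims}.

\begin{defn}\label{def:stationary}
An $n$-rectifiable measure $\mu$ on a Hadamard space $X$ is stationary in an open set $U\subset X$ if
\begin{equation}\label{eq:stationary}
\int\bigl(n\varphi+\varrho_p\langle\nabla\varphi,\nabla\varrho_p\rangle\bigr)\,d\mu\leq0
\end{equation}
for all $p\in X$ and all Lipschitz functions $\varphi\geq0$ with bounded support contained in $U$.
\end{defn}

In Euclidean space this is equivalent to the usual stationarity of the associated varifold, as one sees by sending $p$ to infinity. We have the following analog of Allard's theorem. Here $U(x,R)$ denotes an open ball.

\begin{thm}\label{thm:allard}
For all $n$ and $\alpha\in(0,1)$ there exists $\varepsilon>0$ with the following property. Let $X$ be a Hadamard space and $\mu$ an $n$-rectifiable measure on $X$ which is stationary in $U(x,R)$ and has multiplicity at least $1$ almost everywhere in this ball. If
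$$\mu(U(x,R))\leq(1+\varepsilon)\,b_nR^n,$$
then every point of $\spt\mu\cap U(x,\varepsilon R)$ is $\alpha$-regular.
\end{thm}

\begin{cor}\label{cor:dense}
Let $\mu$ be an $n$-rectifiable measure with integer multiplicity on a Hadamard space, stationary in an open set $U$, and let $\alpha\in(0,1)$. Then the $\alpha$-regular points are open and dense in $\spt\mu\cap U$, and they include all points with $\Theta=1$. If the multiplicity is $1$ almost everywhere, then $\hm^n$-almost every point of $\spt\mu\cap U$ is $\alpha$-regular.
\end{cor}

The last statement applies to soap films. Call a countably $\hm^n$-rectifiable Borel set $E$ of finite measure \emph{minimal in $U$} if $\hm^n(E)\leq\hm^n(F(E))$ for every Lipschitz map $F\colon X\to X$ which is the identity outside a bounded closed subset of $U$. For such a set, $\hm^n\on E$ is stationary in $U$ by Proposition~\ref{prop:first-variation}.

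Our charts are only bi-H\"older. We do not know whether they can be chosen bi-Lipschitz.

The proofs rest on Theorem~\ref{thm:rigidity}, a rigidity result for ultra-limits. Near equality in the monotonicity formula at a point forces the measure to be almost invariant, up to scaling, under geodesic contraction towards that point. In an ultra-limit the invariance is exact. A comparison of measures of balls then turns the ${\rm CAT}(0)$ inequality into an equality, and this produces the planes which the ambient space lacks.

Several ideas are borrowed. The scheme of passing from almost maximal volume rigidity to a metric Reifenberg theorem is that of Cheeger and Colding \cite{CC97}. The choice of a point of least multiplicity goes back to Allard \cite{All72}, and the dimension estimate follows the method of Federer \cite{Fed70} and Almgren \cite{Alm00}. We combine Gromov's compactness theorem with ultra-limits as Guo and Wenger do in \cite{GW}.

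\medskip

Section~\ref{sec:prelims} collects background. Section~\ref{sec:variation} treats the first variation and its consequences, and Section~\ref{sec:limits} contains the rigidity theorem. In Section~\ref{sec:regular} we prove Theorem~\ref{thm:allard}, Corollary~\ref{cor:dense} and Theorem~\ref{thm:main}(i). Theorem~\ref{thm:main}(ii) and Theorem~\ref{thm:example} are proved in Section~\ref{sec:singular}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Basic notation}

Closed and open balls are written $B(x,r)$ and $U(x,r)$. We denote Lebesgue measure by $\leb^n$, Hausdorff measure by $\hm^\sigma$ and Hausdorff content by $\hm^\sigma_\infty$.

Let $X$ be a Hadamard space; see \cite{BH99} for the facts below. For $p,y\in X$ and $s\in[0,1]$ let $h^p_s(y)$ be the point on the geodesic from $p$ to $y$ at distance $s\,d(p,y)$ from $p$. Then $h^p_s\circ h^p_t=h^p_{st}$, and triangle comparison gives
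\begin{align}
d(z,h^p_s(y))^2&\leq(1-s)\,d(z,p)^2+s\,d(z,y)^2-s(1-s)\,d(p,y)^2,\label{eq:cat1}\\
d(h^p_s(y),h^p_t(z))^2&\leq st\,d(y,z)^2+(s-t)\bigl(s\varrho_p(y)^2-t\varrho_p(z)^2\bigr).\label{eq:cat2}
\end{align}
In particular, $h^p_s$ is $s$-Lipschitz. Nearest point projections to closed convex sets are $1$-Lipschitz. If one angle of a geodesic triangle equals its comparison angle, then the triangle spans a convex set isometric to the solid comparison triangle \cite[II.2.9]{BH99}. By Lang and Schroeder \cite{LS97}, every $L$-Lipschitz map from a subset of $\R^n$ to $X$ has an $L$-Lipschitz extension to $\R^n$.

We need the metric version of Reifenberg's theorem \cite[Appendix 1]{CC97} in the following local form.

\begin{thm}[Cheeger--Colding]\label{thm:reifenberg}
For all $n$ and $\alpha\in(0,1)$ there exists $\eta>0$ such that the following holds. Let $Y$ be a complete metric space, $y_0\in Y$ and $r_0>0$. Suppose that for all $y\in B(y_0,r_0)$ and $0<r\leq r_0$ the ball $B(y,r)$ is within Gromov--Hausdorff distance $\eta r$ of the ball of radius $r$ in $\R^n$. Then some open neighborhood of $y_0$ is homeomorphic to an open subset of $\R^n$ by a map which is $\alpha$-H\"older together with its inverse.
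\end{thm}

\subsection{Ultra-limits of metric spaces}

Let $\omega$ be a non-principal ultrafilter on $\N$ and let $(X_j,x_j)$ be pointed Hadamard spaces. Their ultra-limit $X_\omega$ consists of the classes $[y_j]$ of sequences $y_j\in X_j$ with $d(x_j,y_j)$ bounded, with distance $\wlim d(y_j,z_j)$. It is a Hadamard space, and $h^p_s(y)=[h^{p_j}_s(y_j)]$ for $p=[p_j]$ and $y=[y_j]$. Uniformly Lipschitz functions $f_j$ on $X_j$ with $f_j(x_j)$ bounded have an ultra-limit $f([y_j]):=\wlim f_j(y_j)$.

\subsection{Rectifiable measures and integral currents}

An \emph{$n$-rectifiable measure} on a Hadamard space $X$ is a finite measure $\mu=\vartheta\,\hm^n\on E$, where $E$ is a countably $\hm^n$-rectifiable Borel set and the multiplicity $\vartheta$ is a positive Borel function. By \cite{Kir94}, $\Theta=\vartheta$ holds $\mu$-almost everywhere. Moreover, $E$ is covered up to a null set by disjoint sets $\psi_i(K_i)$, where $\psi_i\colon\R^n\to X$ is Lipschitz and is bi-Lipschitz on the compact set $K_i$.

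At almost every $a\in K_i$ the metric differential $\md(\psi_i)_a$ exists \cite{Kir94} and is a norm induced by an inner product \cite[Lemma 4.3]{Wen06}. For a Lipschitz function $f$ on $X$ and $y=\psi_i(a)$, we let $\nabla f(y)$ be the gradient of $f\circ\psi_i$ at $a$ with respect to this inner product. It is defined $\mu$-almost everywhere, and $|\nabla f|$ is at most the Lipschitz constant of $f$. Likewise, the Jacobian $J_F(y)$ of a Lipschitz map $F\colon X\to X$ is the Jacobian of the seminorm $\md(F\circ\psi_i)_a$ with respect to this inner product.

For integral currents we refer to \cite{AK00}. Since tangent norms are Euclidean, the mass measure $\|T\|$ of $T\in\bI_n(X)$ is an $n$-rectifiable measure with integer multiplicity \cite[Section 9]{AK00}. The area formula gives
\begin{equation}\label{eq:area}
\mass(F_\#T)\leq\int J_F\,d\|T\|,\qquad \hm^n(F(E))\leq\int_EJ_F\,d\hm^n.
\end{equation}
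We also use the following standard facts.
\begin{enumerate}
\item[(a)] If $B(y,R)$ misses $\spt\partial T$, then $T_t:=T\on B(y,t)$ is integral for almost every $t<R$, its boundary is supported in $\spt T\cap\{\varrho_y=t\}$, and $\int_0^R\mass(\partial T_t)\,dt\leq\|T\|(B(y,R))$. If $T$ is area minimizing, then so is $T_t$.
\item[(b)] If $\Pi\colon X\to\R^n$ has $1$-Lipschitz coordinates, then $\Pi_\#T$ is given by an integer valued function $u\in L^1(\R^n)$ with $|u|\leb^n\leq\Pi_\#\|T\|$. This function is constant on every connected open set which misses $\Pi(\spt\partial T)$.
\item[(c)] Let $Z\in\bI_{n-1}(X)$ be a cycle and $G\colon X\to X$ an $L$-Lipschitz map which moves points of $\spt Z$ by at most $\delta$. The geodesic homotopy yields $H\in\bI_n(X)$ with $\partial H=Z-G_\#Z$ and $\mass(H)\leq C(n,L)\,\delta\,\mass(Z)$; see \cite{Wen05}.
\end{enumerate}

\section{First variation and geodesic contractions}\label{sec:variation}

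In this section $X$ is a Hadamard space. When $p$ is fixed we abbreviate $\varrho:=\varrho_p$.

\begin{prop}\label{prop:first-variation}
If $T\in\bI_n(X)$ is area minimizing, then $\|T\|$ is stationary in $X\setminus\spt\partial T$. If $E$ is minimal in $U$, then $\hm^n\on E$ is stationary in $U$.
\end{prop}

\begin{proof}
Let $\mu$ be the measure in question and let $p,\varphi$ be as in Definition~\ref{def:stationary}. For small $\tau>0$ put $s:=1-\tau\varphi$ and $F(y):=h^p_{s(y)}(y)$. This map is the identity outside $\spt\varphi$. It is Lipschitz, because
$$d(F(y),F(z))\leq|s(y)-s(z)|\,\varrho(y)+d(y,z)$$
and $\varrho$ is bounded on $\spt\varphi$. Apply \eqref{eq:cat2} to the points $\psi_i(a)$ and $\psi_i(a+tv)$, divide by $t^2$ and let $t\to0$. For almost every $a\in K_i$ we get
$$\md(F\circ\psi_i)_a(v)^2\leq s^2|v|^2+2s\varrho\,\langle\nabla s,v\rangle\langle\nabla\varrho,v\rangle+\varrho^2\langle\nabla s,v\rangle^2.$$
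Hence $J_F$ is at most the square root of the determinant of the quadratic form on the right. This gives, uniformly,
$$J_F\leq1-\tau\bigl(n\varphi+\varrho\langle\nabla\varphi,\nabla\varrho\rangle\bigr)+O(\tau^2).$$
By \eqref{eq:area} and minimality, $\mu(X)\leq\int J_F\,d\mu$. Letting $\tau\to0$ yields \eqref{eq:stationary}.
\end{proof}

The monotonicity formula now follows by the classical computation. For minimizing currents the monotonicity of $\Theta(p,\cdot)$ is in \cite{Wen06}, but we also need the remainder term.

\begin{prop}\label{prop:monotonicity}
If $\mu$ is stationary in $U(p,R)$ and $0<a<r<R$, then
\begin{equation}\label{eq:monotonicity}
b_n\bigl(\Theta(p,r)-\Theta(p,a)\bigr)\geq\int_{\{a<\varrho\leq r\}}\varrho^{-n}\bigl(1-|\nabla\varrho|^2\bigr)\,d\mu.
\end{equation}
\end{prop}

\begin{proof}
Let $\chi$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[1+\delta,\infty)$, where $\delta>0$ is small. Put $I(t):=t^{-n}\int\chi(\varrho/t)\,d\mu$. Inequality \eqref{eq:stationary} with $\varphi=\chi(\varrho/t)$ gives
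$$I'(t)\geq-t^{-n-1}\int\frac{\varrho}{t}\,\chi'\Bigl(\frac{\varrho}{t}\Bigr)\bigl(1-|\nabla\varrho|^2\bigr)\,d\mu.$$
Integrate over $[a,r]$ and let $\delta\to0$.
\end{proof}

Thus, if $\mu$ is stationary in $U$, then $\Theta$ exists and is upper semi-continuous on $U$. Suppose that $\vartheta\geq1$ almost everywhere in $U$. The points with $\Theta=\vartheta\geq1$ are dense in $\spt\mu\cap U$, and therefore
\begin{equation}\label{eq:lower}
\Theta(y,r)\geq\Theta(y)\geq1\qquad\text{if $y\in\spt\mu$, $U(y,R)\subset U$ and $r<R$.}
\end{equation}

The next lemma is the key estimate. Its error term is
$$\mathcal{E}(p,r):=\int_{B(p,r)}\varrho\sqrt{1-|\nabla\varrho|^2}\,d\mu.$$
By \eqref{eq:monotonicity} and the Cauchy--Schwarz inequality, for $0<a<r<R$,
\begin{equation}\label{eq:error}
\mathcal{E}(p,r)\leq b_na^{n+1}\Theta(p,a)+b_nr^{n+1}\sqrt{\Theta(p,r)\bigl(\Theta(p,r)-\Theta(p,a)\bigr)}.
\end{equation}

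\begin{lem}\label{lem:contraction}
Let $\mu$ be stationary in $U(p,R)$, let $r<R$ and $s\in(0,1)$. If $\varphi\geq0$ is $1$-Lipschitz and vanishes outside $B(p,sr)$, then
$$s^n\int\varphi\circ h^p_s\,d\mu\geq\int\varphi\,d\mu-\mathcal{E}(p,r).$$
\end{lem}

\begin{proof}
Write $H_t:=h^p_{e^{-t}}$. We first show that every $1$-Lipschitz function $g$ on $X$ satisfies, at $\mu$-almost every $y$,
\begin{equation}\label{eq:dini}
\liminf_{t\to0^+}\frac{g(H_t(y))-g(y)}{t}\geq-\varrho\,\langle\nabla g,\nabla\varrho\rangle-\varrho\sqrt{1-|\nabla\varrho|^2}.
\end{equation}
Let $y=\psi_i(a)$, where $\psi_i$ is metrically differentiable at $a$ with Euclidean metric differential, and $g\circ\psi_i$ and $\varrho\circ\psi_i$ are differentiable at $a$. With $\varrho$ and all gradients evaluated at $y$, the curve $c(t):=\psi_i(a-t\varrho\nabla\varrho)$ satisfies
\begin{align*}
d(c(t),y)&=t\varrho|\nabla\varrho|+o(t),\\
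d(c(t),p)^2&=\varrho^2-2t\varrho^2|\nabla\varrho|^2+o(t),\\
g(c(t))&=g(y)-t\varrho\langle\nabla g,\nabla\varrho\rangle+o(t).
\end{align*}
By \eqref{eq:cat1},
\begin{align*}
d(c(t),H_t(y))^2&\leq(1-e^{-t})\bigl(d(c(t),p)^2-e^{-t}\varrho^2\bigr)+e^{-t}d(c(t),y)^2\\
&=t^2\varrho^2\bigl(1-|\nabla\varrho|^2\bigr)+o(t^2).
\end{align*}
Since $g$ is $1$-Lipschitz, \eqref{eq:dini} follows.

For $0\leq\tau\leq\log(1/s)$ the function $\varphi_\tau:=\varphi\circ H_\tau$ is non-negative, $1$-Lipschitz and supported in $B(p,r)$. The function $f(\tau):=\int\varphi_\tau\,d\mu$ is Lipschitz, and $\varphi_{\tau+t}=\varphi_\tau\circ H_t$. We apply Fatou's lemma, then \eqref{eq:dini} with $g=\varphi_\tau$, and then \eqref{eq:stationary}. For almost every $\tau$ this gives
$$f'(\tau)\geq-\int\varrho\,\langle\nabla\varphi_\tau,\nabla\varrho\rangle\,d\mu-\mathcal{E}(p,r)\geq nf(\tau)-\mathcal{E}(p,r).$$
Multiply by $e^{-n\tau}$ and integrate over $[0,\log(1/s)]$.
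\end{proof}

\section{Ultra-limits of stationary measures}\label{sec:limits}

Fix $\theta\geq1$. For $j\in\N$ let $X_j$ be a Hadamard space, $\mu_j$ an $n$-rectifiable measure on $X_j$ and $x_j\in\spt\mu_j$. We assume that $\mu_j$ is stationary and has multiplicity at least $1$ in $U(x_j,R_j)$, and that
\begin{equation}\label{eq:setting}
R_j\to\infty,\qquad\limsup_{j\to\infty}\frac{\mu_j(U(x_j,R_j))}{b_nR_j^n}\leq\theta.
\end{equation}
Let $y_j\in\spt\mu_j$ be at bounded distance from $x_j$ and let $r>0$. By monotonicity and \eqref{eq:lower},
\begin{equation}\label{eq:pinching}
1\leq\liminf_{j\to\infty}\Theta_j(y_j,r)\leq\limsup_{j\to\infty}\Theta_j(y_j,r)\leq\theta.
\end{equation}

A packing argument based on \eqref{eq:lower} shows that the sets $S_j:=\spt\mu_j\cap B(x_j,R_j/2)$ are compact. It also shows that for each fixed $R$ the sets $S_j\cap B(x_j,R)$ are uniformly totally bounded. By Gromov's compactness theorem we may pass to a subsequence and embed all $S_j$ isometrically into one proper metric space $Y$, in such a way that $(S_j,x_j)$ converges in the pointed Hausdorff sense and $\mu_j\on S_j$ converges weakly to a measure $\mu$.

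Fix a non-principal ultrafilter $\omega$. As in \cite[Section 2]{GW}, the limit set is canonically isometric to
$$S:=\{[y_j]:y_j\in S_j\}\subset X_\omega.$$
So $S$ is proper, and we regard $\mu$ as a measure on $S$. The following properties are immediate.
\begin{itemize}
\item If $f$ is the ultra-limit of uniformly bounded and uniformly Lipschitz functions $f_j$ which vanish outside $B(x_j,R)$, then $\wlim\int f_j\,d\mu_j=\int f\,d\mu$.
\item Every $1$-Lipschitz function on $S$ is the restriction of an ultra-limit of $1$-Lipschitz functions on $X_j$. To see this, extend it to $Y$, restrict to $S_j$ and extend to $X_j$.
\item We have $\mu(U(y,r))\leq\wlim\mu_j(B(y_j,r))\leq\mu(B(y,r))$ for $y=[y_j]\in S$.
\end{itemize}
By \eqref{eq:pinching} it follows that $\spt\mu=S$ and
\begin{equation}\label{eq:ahlfors}
b_nr^n\leq\mu(B(y,r))\leq\theta\,b_nr^n\qquad\text{for all $y\in S$ and $r>0$.}
\end{equation}
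We define the \emph{spine} of $\mu$ by
$$\Sigma:=\{y\in S:\ \mu(B(y,r))=\theta\,b_nr^n\text{ for all }r>0\}.$$

\begin{thm}\label{thm:rigidity}
Let $p,q\in\Sigma$, $w\in S$ and $s\in(0,1)$.
\begin{enumerate}
\item[(i)] We have $(h^p_s)_\#\mu=s^{-n}\mu$ and $h^p_s(S)=S$.
\item[(ii)] We have $h^p_s(q)\in\Sigma$ and
\begin{align}
d(h^p_s(q),h^p_s(w))&=s\,d(q,w),\label{eq:dilation}\\
d(w,h^p_s(q))^2&=(1-s)\,d(w,p)^2+s\,d(w,q)^2-s(1-s)\,d(p,q)^2.\label{eq:flat}
\end{align}
\item[(iii)] The spine is isometric to a convex subset of a Hilbert space.
\item[(iv)] If $\theta=1$, then $S$ is isometric to $\R^n$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $h:=h^p_s$ and $p=[p_j]$ with $p_j\in S_j$.

(i) Since $p\in\Sigma$, we have $\wlim\Theta_j(p_j,r)=\theta$ for every $r>0$. Letting $a\to0$ after taking the ultra-limit in \eqref{eq:error}, we find $\wlim\mathcal{E}_j(p_j,r)=0$ for every $r$.

Let $\varphi\geq0$ be a $1$-Lipschitz function on $X_\omega$ with bounded support. For finitely many points $z^k=[z^k_j]\in S$ put
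$$\tilde\varphi:=\max_k\bigl(\varphi(z^k)-d(z^k,\cdot)\bigr)^+\leq\varphi.$$
This is the ultra-limit of the functions defined by the same formula with the points $z^k_j$, and these vanish outside $B(p_j,sr)$ for some fixed $r$. Lemma~\ref{lem:contraction} therefore gives
$$s^n\int\varphi\circ h\,d\mu\geq s^n\int\tilde\varphi\circ h\,d\mu\geq\int\tilde\varphi\,d\mu.$$
As the $z^k$ become dense in the compact set $S\cap\spt\varphi$, the last integral tends to $\int\varphi\,d\mu$. Hence $s^nh_\#\mu\geq\mu$. Both measures assign the value $\theta b_nr^n$ to each ball $B(p,r)$, so they are equal. The set $h(S)$ is closed because $h|_S$ is proper. It is therefore the support of $h_\#\mu$, which is $S$.

(ii) Put $z:=h(q)\in S$ and let $r>0$. Since $h$ is $s$-Lipschitz, the set $V:=h^{-1}(U(z,sr))$ contains $U(q,r)$. By (i) and \eqref{eq:ahlfors},
$$\theta b_nr^n=\mu(U(q,r))\leq\mu(V)=s^{-n}\mu(U(z,sr))\leq\theta b_nr^n.$$
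Equality holds throughout. Thus $z\in\Sigma$ and $\mu(V\setminus U(q,r))=0$.

Suppose that $d(z,h(w))<s\,d(q,w)$, and choose $r$ with $d(z,h(w))<sr<s\,d(q,w)$. Then $V\setminus U(q,r)$ contains a neighborhood of $w$, and this neighborhood has positive measure. This contradiction proves \eqref{eq:dilation}. Next, \eqref{eq:dilation} and \eqref{eq:cat1} give
$$s^2d(q,w)^2=d(z,h(w))^2\leq(1-s)s^2d(p,q)^2+s\,d(z,w)^2-s(1-s)\,d(p,w)^2.$$
This is the inequality ``$\geq$'' in \eqref{eq:flat}. The opposite inequality is \eqref{eq:cat1}.

(iii) By (ii), $\Sigma$ is convex. Fix $o\in\Sigma$ and define on $\Sigma$ the symmetric kernel
$$\kappa(y,z):=\tfrac12\bigl(d(o,y)^2+d(o,z)^2-d(y,z)^2\bigr).$$
By \eqref{eq:flat} it is affine along geodesics in each variable. Let $y_1,\dots,y_m\in\Sigma$ and $c_1,\dots,c_m\in\R$. Put $y_0:=o$ and $c_0:=-\sum_{i\geq1}c_i$. For small $\delta>0$ we can write $\delta c_i=t_i-t_i'$ with probability vectors $t$ and $t'$.

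By iterating geodesic interpolation we find $y,y'\in\Sigma$ with $\kappa(y,\cdot)=\sum t_i\kappa(y_i,\cdot)$ and $\kappa(y',\cdot)=\sum t'_i\kappa(y_i,\cdot)$. Since $\kappa(o,\cdot)=0$,
$$\delta^2\sum_{i,l\geq1}c_ic_l\,\kappa(y_i,y_l)=\kappa(y,y)-2\kappa(y,y')+\kappa(y',y')=d(y,y')^2\geq0.$$
So $\kappa$ is positive semi-definite, and $\Sigma$ embeds isometrically into a Hilbert space. Geodesics are mapped to segments, so the image is convex.

(iv) If $\theta=1$, then $\Sigma=S$ by \eqref{eq:ahlfors}, so $S$ is a closed convex subset of a Hilbert space. By \eqref{eq:ahlfors} it has Hausdorff dimension $n$. Its affine hull is therefore a copy of $\R^n$. Differentiating $\mu$ with respect to $\leb^n$, we obtain $\mu=\leb^n\on S$. At a boundary point $y$ of $S$ we would have $\mu(B(y,r))\leq\frac12b_nr^n$, which contradicts \eqref{eq:ahlfors}. Hence $S=\R^n$.
\end{proof}

\section{Regular points}\label{sec:regular}

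\begin{proof}[Proof of Theorem~\ref{thm:allard}]
Let $\eta$ be given by Theorem~\ref{thm:reifenberg}. It suffices to find $\varepsilon>0$ such that, under the hypotheses of the theorem, the set $\spt\mu\cap B(y,r)$ is within Gromov--Hausdorff distance $\eta r$ of the Euclidean $r$-ball whenever $y\in\spt\mu\cap U(x,\varepsilon R)$ and $0<r\leq\varepsilon R$.

Suppose that this fails for each term of a sequence $\varepsilon_j\to0$, with data $X_j$, $\mu_j$, $x_j$, $R_j$, $y_j$, $r_j$. Multiply the metric by $r_j^{-1}$ and the measure by $r_j^{-n}$. We then have $r_j=1$ and $R_j\geq1/\varepsilon_j$. The measure $\mu_j$ is stationary in $U(y_j,R_j')$, where $R_j':=(1-\varepsilon_j)R_j\to\infty$, and
$$\mu_j(U(y_j,R_j'))\leq(1+\varepsilon_j)(1-\varepsilon_j)^{-n}\,b_n(R_j')^n.$$
So \eqref{eq:setting} holds with base points $y_j$ and $\theta=1$. By Theorem~\ref{thm:rigidity}(iv), a subsequence of the pointed supports converges to $\R^n$. The closed unit ball of $\R^n$ is the closure of the open one, so the sets $\spt\mu_j\cap B(y_j,1)$ converge to it. This is a contradiction.
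\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
The set of $\alpha$-regular points is open by definition. Let $V\subset U$ be an open set which meets $\spt\mu$, and let $m$ be the least integer such that $\{\vartheta=m\}\cap V$ has positive measure. There is a point $x\in V\cap\spt\mu$ with $\Theta(x)=m$. The measure $\mu/m$ is stationary in $V$, has multiplicity at least $1$ there, and has density $1$ at $x$. Theorem~\ref{thm:allard}, applied in a small ball around $x$, shows that $x$ is $\alpha$-regular. This proves density. Applied to $\mu$ itself, the theorem shows that every point with $\Theta=1$ is $\alpha$-regular.

If $\vartheta=1$ almost everywhere, then the remaining points form a $\mu$-null set. By \eqref{eq:lower} and the Vitali covering lemma, this set is also $\hm^n$-null.
\end{proof}

Theorem~\ref{thm:main}(i) follows from Corollary~\ref{cor:dense} and Proposition~\ref{prop:first-variation}.

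\section{The size of the singular set}\label{sec:singular}

We return to the setting of Section~\ref{sec:limits}.

\begin{prop}\label{prop:integer}
Suppose that $\mu_j=\|T_j\|$, where $T_j\in\bI_n(X_j)$ is area minimizing and $\spt\partial T_j$ misses $U(x_j,R_j)$. If $\Sigma$ contains an isometric copy $D$ of a closed ball in $\R^{n-1}$, then $\theta$ is an integer.
\end{prop}

\begin{proof}
We identify $D$ with a ball around the origin in $\R^{n-1}\times\{0\}$, and we denote its center in $\Sigma$ by $o$. Put $\R^n_+:=\R^{n-1}\times[0,\infty)$.

\smallskip
\emph{Step 1: a map to the half-space.}
Let $w\in S$. By \eqref{eq:flat} the function $q\mapsto d(w,q)^2-|q|^2$ is affine on $D$. So it equals $d(w,o)^2-2\langle\pi(w),q\rangle$ for some $\pi(w)\in\R^{n-1}$. Since $d(w,\cdot)$ is $1$-Lipschitz, $|\pi(w)|\leq d(w,o)$. Hence there is a unique point $\Pi(w)\in\R^n_+$ with
$$d(w,q)=|\Pi(w)-q|\qquad\text{for all $q\in D$.}$$
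In particular, $|\Pi(w)|=d(w,o)$. A point of $\R^n_+$ is determined by its distances to an open subset of $\R^{n-1}$. Therefore \eqref{eq:dilation} implies
\begin{equation}\label{eq:equivariant}
\Pi(h^q_s(w))=q+s(\Pi(w)-q)\qquad\text{for $q\in D$ and $s\in(0,1)$.}
\end{equation}

For $w$ near $o$, the point $\pi(w)$ is the nearest point to $w$ in $D$, and the last coordinate of $\Pi(w)$ is $d(w,D)$. So all coordinates of $\Pi$ are $1$-Lipschitz near $o$. We have $\Pi=s^{-1}\Pi\circ h^o_s$, and $h^o_s$ is $s$-Lipschitz. Hence the coordinates are $1$-Lipschitz on all of $S$.

By \eqref{eq:equivariant} and Theorem~\ref{thm:rigidity}(i), the measure $\nu:=\Pi_\#\mu$ is homogeneous of degree $n$ about every $q\in D$. Composing one such dilation with the inverse of another, we see that $\nu$ is invariant under translations along $\R^{n-1}$. Together with homogeneity this shows that $\nu$ is a multiple of $\leb^n\on\R^n_+$. Since $\nu(B(0,r))=\mu(B(o,r))=\theta b_nr^n$, we obtain
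\begin{equation}\label{eq:push}
\Pi_\#\mu=2\theta\,\leb^n\on\R^n_+.
\end{equation}

\smallskip
\emph{Step 2: flat sheets.}
The fibers of $\Pi$ have uniformly bounded cardinality. Indeed, for small $r$, the $r$-balls around finitely many points of a fiber are disjoint, each has measure at least $b_nr^n$, and all are mapped into one ball of radius $\sqrt n\,r$. The bound follows from \eqref{eq:push}. Choose $\zeta$ in the interior of $\R^n_+$ whose fiber $\{w_1,\dots,w_k\}$ has maximal cardinality among interior points.

By Theorem~\ref{thm:rigidity}(i) we can write $w_i=h^o_{1/2}(w')$ with $w'\in S$, and then $\Pi(w')=2\zeta$. Let $P\subset S$ be the union of the geodesics from $w'$ to the points of $D$. For $q\neq q'$ in $D$, equation \eqref{eq:dilation} shows that the angle at $q$ of the triangle $q,q',w'$ equals its comparison angle. So this triangle is flat, with comparison triangle $q,q',2\zeta$. By \eqref{eq:equivariant}, $\Pi$ therefore maps $P$ isometrically onto the convex hull of $D\cup\{2\zeta\}$. This hull contains $\zeta$ in its interior.

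Thus $\Pi$ has isometric sections $\iota_1,\dots,\iota_k$ near $\zeta$ with $\iota_i(\zeta)=w_i$. Near $\zeta$ their images are disjoint, and by the maximality of $k$ they exhaust all fibers. Choose $r>0$ so small that $B(\zeta,2r)\subset\R^n_+$, the balls $B(w_i,2r)$ are far apart compared with $r$, and
\begin{equation}\label{eq:sheets}
S\cap B(w_i,2r)=\iota_i(B(\zeta,2r)),\qquad\Pi^{-1}(B(\zeta,2r))=\bigcup_{i=1}^k\iota_i(B(\zeta,2r)).
\end{equation}

\smallskip
\emph{Step 3: each sheet has integer weight.}
Choose maps $\Pi_j\colon X_j\to\R^n$ with $1$-Lipschitz coordinates whose ultra-limit restricts to $\Pi$ on $S$. Write $w_i=[w_{ij}]$. Below, $C$ denotes constants independent of $j$ and $\delta$.

By fact (a) of Section~\ref{sec:prelims} there are radii $t_j\in[r/2,r]$ such that, for large $j$, the currents $T_{ij}:=T_j\on B(w_{ij},t_j)$ are integral and area minimizing, with $\mass(\partial T_{ij})\leq C$. Put $t:=\wlim t_j$. By \eqref{eq:push} and \eqref{eq:sheets}, the sphere of radius $t$ around $w_i$ is $\mu$-null. Hence
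$$\wlim\mass(T_{ij})=\mu(B(w_i,t)).$$

Let $u_{ij}$ be the integer valued function which represents $(\Pi_j)_\#T_{ij}$, and let $\delta>0$ be small. For $\omega$-almost all $j$, the set $\Pi_j(\spt\partial T_{ij})$ lies within distance $\delta$ of the sphere $\partial B(\zeta,t)$. By fact (b), $u_{ij}$ vanishes outside $B(\zeta,t+\delta)$ and is constant on $U(\zeta,t-\delta)$. These constants are bounded, so for $\omega$-almost all $j$ they equal one integer $d_i$, which does not depend on $\delta$. On the remaining annulus, the integral of $|u_{ij}|$ has ultra-limit at most $C\delta$, by fact (b) and \eqref{eq:push}. It follows that
$$|d_i|\,b_nt^n=\wlim\|u_{ij}\|_{L^1}\leq\wlim\mass(T_{ij}).$$

For the opposite inequality, take a finite $\delta$-net in $B(\zeta,2r)$ and represent its image under $\iota_i$ by sequences of points in $S_j$. For $\omega$-almost all $j$ this defines a $(1+\delta)$-Lipschitz map from the net to $X_j$. By the theorem of Lang and Schroeder it extends to a $(1+\delta)$-Lipschitz map $\iota_{ij}\colon\R^n\to X_j$. By \eqref{eq:sheets}, for $\omega$-almost all $j$ the map $G:=\iota_{ij}\circ\Pi_j$ moves points of $\spt T_{ij}$ by at most $C\delta$.

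Fact (c) provides a current $H$ with $\mass(H)\leq C\delta$ such that $G_\#T_{ij}+H$ has the same boundary as $T_{ij}$. Since $T_{ij}$ is area minimizing,
$$\mass(T_{ij})\leq(1+\delta)^n\|u_{ij}\|_{L^1}+C\delta.$$
Letting $\delta\to0$, we conclude that $\mu(B(w_i,t))=|d_i|\,b_nt^n$. Summing over $i$ and using \eqref{eq:push} and \eqref{eq:sheets}, we get
\begin{equation}\label{eq:sum}
2\theta=|d_1|+\dots+|d_k|.
\end{equation}

\smallskip
\emph{Step 4: parity.}
Write $o=[o_j]$. Restrict $T_j$ to a ball around $o_j$ with radius in $[|\zeta|+r+2,\,|\zeta|+r+3]$, chosen so that the restriction is integral. Let $v_j$ represent its push-forward under $\Pi_j$.

Recall that $|\Pi|=d(o,\cdot)$ on $S$. So for $\omega$-almost all $j$ the image of the boundary misses $U(0,|\zeta|+1)$, and $v_j$ is constant on this ball. Since $\Pi(S)\subset\R^n_+$, for $\omega$-almost all $j$ the function $v_j$ vanishes where the last coordinate is less than $-1/2$. Hence $v_j=0$ on $U(0,|\zeta|+1)$.

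By \eqref{eq:sheets}, for $\omega$-almost all $j$ we also have $v_j=u_{1j}+\dots+u_{kj}$ on $U(\zeta,r/4)$. Therefore $d_1+\dots+d_k=0$. The right-hand side of \eqref{eq:sum} is thus even, and $\theta$ is an integer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Fix $\sigma>n-2$. For rational $a$ put $A_a:=\{y\in M:\Theta(y)>a\}$. By \cite[2.10.19(2)]{Fed69} there is a constant $c=c(\sigma)>0$ such that
\begin{equation}\label{eq:content}
\limsup_{r\to0}r^{-\sigma}\hm^\sigma_\infty(A_a\cap B(x,r))>c
\end{equation}
for $\hm^\sigma$-almost every $x\in A_a$. So for $\hm^\sigma$-almost every $x\in M$, inequality \eqref{eq:content} holds for all rational $a<\Theta(x)$. We claim that $\theta:=\Theta(x)$ is an integer at every such point.

Choose rational numbers $a_j<\theta$ with $a_j\to\theta$, and radii $r_j\to0$ with
$$\hm^\sigma_\infty(A_{a_j}\cap B(x,r_j))\geq c\,r_j^\sigma.$$
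Let $X_j$ be $X$ with the metric multiplied by $r_j^{-1}$, and let $T_j$ be $T$ viewed as a current in $X_j$. Then \eqref{eq:setting} holds with $x_j=x$ and $R_j=r_j^{-1/2}$. Form $S$, $\mu$ and $\Sigma$ as in Section~\ref{sec:limits}.

Let $A\subset S$ be the ultra-limit of the rescaled sets $A_{a_j}\cap B(x,r_j)$. It is compact. A finite cover of $A$ by open balls lifts to a cover of the $j$-th set by balls of the same radii for $\omega$-almost all $j$. Hence $\hm^\sigma(A)>0$. If $y=[y_j]$ with $y_j\in A_{a_j}\cap B(x,r_j)$, then $\Theta_j(y_j,r)>a_j$ for every $r$ and all large $j$, by monotonicity. Together with \eqref{eq:ahlfors} this gives $A\subset\Sigma$.

By Theorem~\ref{thm:rigidity}(iii), $\Sigma$ is thus a convex subset of a Hilbert space with $\hm^\sigma(\Sigma)>0$. As $\sigma>n-2$, it contains an $(n-1)$-dimensional ball. Proposition~\ref{prop:integer} now proves the claim, and (ii) follows.

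The final assertion of Theorem~\ref{thm:main} follows from (i), (ii) and \eqref{eq:lower}, because a point with $\Theta<2$ which is not $\alpha$-regular satisfies $1<\Theta<2$.
\end{proof}

We end with the example. Two copies of a holomorphic disc will be made to touch along a Cantor set of positive area.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $\Delta\subset\C$ be the closed unit disc. Let $K$ be a compact totally disconnected subset of its interior with positive area. Define a holomorphic bi-Lipschitz embedding of $\Delta$ into complex $\ell^2$ by
$$f(z):=\bigl(2^{-m}z^m\bigr)_{m\geq1}.$$
Let $Q$ and $Q_K$ be the closed convex hulls of $f(\Delta)$ and $f(K)$. Both are compact.

We claim that $f(\Delta)\cap Q_K=f(K)$. If $f(z)\in Q_K$, then there is a probability measure $\lambda$ on $K$ with $z^m=\int\xi^m\,d\lambda(\xi)$ for all $m$. Hence $|P(z)|\leq\max_K|P|$ for every polynomial $P$. The complement of $K$ is connected, so Runge's theorem gives $z\in K$.

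Glue two copies of $Q$ along $Q_K$, and let $X$ be the product of the resulting space with $I:=[0,1]^{n-2}$. By Reshetnyak's gluing theorem \cite[II.11.1]{BH99}, $X$ is a compact Hadamard space. The two copies of $f$ give embeddings $F_1,F_2\colon\Delta\times I\to X$, whose images meet exactly in $F_1(K\times I)$. Let $T$ be the sum of the push-forwards of $\Delta\times I$, with its standard orientation, under $F_1$ and $F_2$. Then
$$\mass(T)\leq2\int_\Delta|f'|^2\,d\leb^2.$$

To see that $T$ is area minimizing, fold the two copies of $Q$ onto one and project to the first $N$ coordinates. This gives a $1$-Lipschitz map $X\to\C^N\times\R^{n-2}$. It sends $T$ to twice the product of $I$ with the holomorphic disc $f_N(\Delta)$, where $f_N$ consists of the first $N$ coordinates of $f$. By Wirtinger's inequality, this current is calibrated by the wedge product of the K\"ahler form with the volume form of $\R^{n-2}$. Hence every $T'\in\bI_n(X)$ with $\partial T'=\partial T$ satisfies
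$$\mass(T')\geq2\int_\Delta|f_N'|^2\,d\leb^2.$$
Letting $N\to\infty$ gives $\mass(T')\geq\mass(T)$.

Since $\Delta\setminus K$ is dense in $\Delta$, the support of $T$ is the union of the images of $F_1$ and $F_2$. Let $y\in F_1(K\times(0,1)^{n-2})$, so that $y\notin\spt\partial T$. Suppose that $\spt T$ is an $n$-manifold near $y$. By invariance of domain, the image of $F_1$ then contains a neighborhood of $y$ in $\spt T$. But $y$ is a limit of points of $F_2((\Delta\setminus K)\times I)$, and none of these lies in the image of $F_1$. So $\spt T$ is not an $n$-manifold near any point of $F_1(K\times(0,1)^{n-2})$, and this set has positive $\hm^n$-measure.
\end{proof}

\end{document}
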